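\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ques}{Question}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Absolutely Simple Jacobians of Every Dimension]{Absolutely Simple Jacobians of Every Dimension over Every Field of Characteristic at Least Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howe and Zhu asked whether a given field carries absolutely simple Jacobians of every dimension. We show that it does whenever the characteristic is different from $2$ and $3$, with no exceptional field and no exceptional dimension. More precisely, for each prime $p\geq5$ and each $g\geq3$ we construct a curve over $\F_p$ of genus $g$ and gonality at most $4$ whose Jacobian is absolutely simple and has twice an odd number of points. The numerator of its zeta function is a quadratic $L$--function, which we control modulo $4$ along a tower of double covers dictated by the binary digits of $g-1$.
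\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the arithmetic of curves is to decide how their Jacobians can decompose. An abelian variety is called \emph{absolutely simple} if it has no proper non--zero abelian subvariety over an algebraic closure of the ground field. The Jacobian of a generic curve has this property, but producing examples over a prescribed field becomes harder as the field becomes smaller.

In characteristic zero there are examples in every dimension, by work of Mori \cite{M} and Zarhin \cite{Z}. Chai and Oort \cite{CO} proved the same over the algebraic closure of a finite field. Over a finite field $\F_q$ the problem is governed by the factorization of the numerator of the zeta function. Chavdarov \cite{Ch} showed that this polynomial is irreducible for almost all curves in a family with large monodromy when the genus $g$ is fixed and $q\rightarrow\infty$, and Kowalski \cite{Ko} made his theorem quantitative. These methods need $q$ to be large in terms of $g$.

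For $q$ fixed, Aubry and Blache \cite{AB} obtained, conditionally, infinitely many hyperelliptic curves with irreducible numerator. If $q$ is odd and $Q$ is irreducible of degree $2g+1$, the numerator attached to $y^2=Q(x)$ is congruent to
$$1+T+\cdots+T^{2g}\pmod 2$$
(see \cite{CDF}), and so it is irreducible when $2g+1$ is a prime with primitive root $2$. A proof that there are infinitely many such primes has recently been announced \cite{O}, but the genera reached in this way have density zero.

Howe and Zhu \cite{HZ} proved that absolutely simple \emph{abelian varieties} of every dimension exist over every field, and they raised the following question.

\begin{ques}\label{q:HZ}
Let $k$ be a field. Is there, for every $g\geq1$, a curve of genus $g$ over $k$ whose Jacobian is absolutely simple?
\end{ques}

They showed that such curves exist over every finite field for $g=2$ and $g=3$. Their argument stops there, since a general principally polarized abelian variety of dimension at least $4$ is not a Jacobian.

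Theorem \ref{thm:main} below answers Question \ref{q:HZ} affirmatively for all fields of characteristic at least $5$.

\section{Statement of Results}

Throughout, $p\geq5$ is a prime. Curves are smooth, projective and geometrically connected, and they are defined over $\F_p$ unless we say otherwise. The zeta function of a curve $X$ of genus $g$ is
$$Z_X(T)=\frac{L_X(T)}{(1-T)(1-pT)},$$
where $L_X\in\mathbb{Z}[T]$ has degree $2g$ and $L_X(1)$ is the number of rational points on the Jacobian. We call $X$ \emph{Eisenstein} if
\begin{equation}\label{eq:eis}
L_X(T)\equiv(1+T)^{2g}\pmod 2\qquad\text{and}\qquad L_X(1)\equiv2\pmod4 .
\end{equation}

\begin{thm}\label{thm:main}
For every prime $p\geq5$ and every $g\geq3$ there is an Eisenstein curve of genus $g$ over $\F_p$ which has a map of degree at most $4$ to $\mathbb{P}^1$ and whose Jacobian is absolutely simple.
\end{thm}

\begin{cor}\label{cor:main}
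Let $k$ be a field of characteristic different from $2$ and $3$. For every $g\geq1$ there is a curve of genus $g$ over $k$ whose Jacobian is absolutely simple.
\end{cor}

We prove nothing in characteristics $2$ and $3$. The construction uses Kummer double covers, and it needs more rational points on the line than $\F_3$ provides.

The proof runs as follows. By the trigonal construction of Recillas \cite{Re}, certain quadratic $L$--functions of a trigonal curve $C$ are of the form $L_X$ with $X$ tetragonal. We build $C$ by pulling back an elliptic curve along a chain of quadratic maps of the line. Each step replaces the genus $\gamma$ by $2\gamma$ or $2\gamma+1$, as we choose, and keeps the $2$--part of the class group cyclic. The Jacobian of $C$ is far from simple, but this cyclicity forces a suitable $X$ to be Eisenstein. For odd $g$ that already implies absolute simplicity. For even $g$ one more coefficient is needed modulo $4$, and we obtain it from a product formula for character sums in a double cover (Lemma \ref{lem:product}).

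Several ingredients have precedents. Double covers were used to reach every genus in \cite{EHK}, and Kedlaya \cite{Ke} used the Eisenstein criterion at $2$ to produce simple abelian varieties. Section \ref{sec:genus} is genus theory, for which see \cite{Co,W} in the function field setting. The proof of Lemma \ref{lem:two} adapts the usual proof of R\'edei reciprocity \cite{Ste,Sto}.

\section{Preliminaries on Quadratic Characters and $L$--Functions}

A general reference for the arithmetic of function fields is \cite{Ro}. We write $\lambda$ for the Legendre symbol modulo $p$ and fix a non--residue $n\in\F_p$.

\subsection{Quadratic Characters}
Let $C$ be a curve of genus $\gamma$ with function field $K$. For $f\in K^\times$ let $S(f)$ be the set of places at which $f$ has odd valuation. For $v\notin S(f)$ define $\chi_f(v)\in\F_2$ to be $0$ if $f$ is a square in $K_v$ and $1$ otherwise, and extend $\chi_f$ additively to divisors. Thus $\chi_n$ is the degree modulo $2$. Put
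$$\Sel(K)=\{f\in K^\times: S(f)=\emptyset\}/K^{\times2}.$$
By class field theory, $(f,D)\mapsto\chi_f(D)$ is a perfect pairing
\begin{equation}\label{eq:cft}
\Sel(K)\times\Pic(C)/2\Pic(C)\longrightarrow\F_2 .
\end{equation}
In particular, a finite set of places is of the form $S(f)$ if and only if the sum of its members is killed by $\chi_c$ for all $c\in\Sel(K)$.

Let $\varphi:C'\rightarrow C$ be a double cover with function field $K'=K(\sqrt u)$, involution $\sigma$ and norm $N$. For $f\in K'^\times$ and a place $v\notin\varphi(S(f))$ of $K$ we have
\begin{equation}\label{eq:proj}
\chi_f(\varphi^*v)=\chi_{Nf}(v).
\end{equation}
This is clear for split $v$. For inert $v$ it holds because an element of a finite field is a square exactly when its norm is, and for ramified $v$ both sides vanish.

Suppose that $S(u)\neq\emptyset$. Then $\Sel(K)$ embeds in $\Sel(K')$, and every $f\in\Sel(K')$ has the following two properties.
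\begin{itemize}
\item[(N1)] $Nf\in\Sel(K)$, and $\chi_{Nf}$ vanishes on $S(u)$.
\item[(N2)] If $Nf$ is a square, then $f$ is represented by some $f_0\in K^\times$ with $S(f_0)\subset S(u)$.
\end{itemize}
The first follows from \eqref{eq:proj}. For the second, if $Nf=s^2$ then Hilbert's Theorem 90 gives $f=se/e^\sigma=se^2/Ne$ for some $e\in K'^\times$.

\subsection{$L$--Functions Modulo $2$}
For a finite set of places $S\supset S(f)$ put
$$L_S(T,f)=\prod_{v\notin S}\left(1-(-1)^{\chi_f(v)}T^{\deg v}\right)^{-1},\qquad Z_S(T)=L_S(T,1),$$
and write $L(T,f)$ when $S=S(f)$. These $L$--functions are polynomials if $f\notin\F_p^\times K^{\times2}$. If $S(u)\neq\emptyset$ then $L(T,u)$ has degree $2\gamma-2+\deg S(u)$, and
\begin{equation}\label{eq:factor}
L_{C'}(T)=L_C(T)L(T,u).
\end{equation}
For $S\neq\emptyset$ we also have the polynomial
\begin{equation}\label{eq:Zstar}
Z_S^*(T)=(1-pT)Z_S(T)=\frac{L_C(T)}{1-T}\prod_{v\in S}(1-T^{\deg v}).
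\end{equation}

Call $C$ \emph{unipotent} if $L_C\equiv(1+T)^{2\gamma}\pmod2$. If $C$ is unipotent and the degrees of the places in $S$ are powers of $2$, then
\begin{equation}\label{eq:mod2}
L_S(T,f)\equiv Z_S(T)\equiv(1+T)^{2\gamma-2+\deg S}\pmod 2.
\end{equation}
So a double cover of a unipotent curve, ramified only at such places, is unipotent.

\subsection{The Trigonal Construction}
We need the following form of the theorem of Recillas \cite{Re}.

\begin{lem}\label{lem:recillas}
Let $x\in K$ have degree $3$. Let $f\in K^\times$ have $S(f)\neq\emptyset$, and suppose that its norm to $\F_p(x)$ is a square. Then there is a curve $X$, with a map of degree $4$ to $\mathbb{P}^1$, such that $L_X(T)=L(T,f)$.
\end{lem}

\begin{proof}
Let $f_1,f_2,f_3$ be the images of $f$ under the three embeddings of $K$ in a separable closure of $\F_p(x)$, and write $f_1f_2f_3=e^2$ with $e\in\F_p(x)$. The absolute Galois group of $\F_p(x)$ acts on the set $\Omega$ of the four triples $(r_i)$, indexed by the embeddings, with $r_i^2=f_i$ and $r_1r_2r_3=e$. The space of functions on $\Omega$ is the direct sum of the constants and of three lines, spanned by the signs of $r_1$, $r_2$ and $r_3$. These lines are permuted as the embeddings are. Hence the permutation representation on $\Omega$ is the sum of the trivial representation and the representation induced from the quadratic character of $K(\sqrt f)/K$.

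That character is ramified, so the induced representation has no invariants under the geometric Galois group. This group is therefore transitive on $\Omega$, and $\Omega$ defines a geometrically connected cover $X\rightarrow\mathbb{P}^1$ of degree $4$. The Artin formalism gives $Z_X(T)=Z_{\mathbb{P}^1}(T)L(T,f)$.
\end{proof}

\subsection{A Criterion for Absolute Simplicity}
By the functional equation there is a monic $R_X\in\mathbb{Z}[y]$ of degree $g$ with
\begin{equation}\label{eq:R}
L_X(T)=T^gR_X\left(\frac{(1-T)(1-pT)}{T}\right).
\end{equation}
Condition \eqref{eq:eis} says exactly that $R_X$ is an Eisenstein polynomial at $2$.

\begin{lem}\label{lem:simple}
Let $X$ be an Eisenstein curve of genus $g\geq3$. If $g$ is even, assume also that $R_X'(0)\equiv2\pmod4$. Then the Jacobian of $X$ is absolutely simple.
\end{lem}

\begin{proof}
Let $P(t)=t^{2g}L_X(1/t)$ be the characteristic polynomial of Frobenius. It is irreducible, since $P(t+1)$ is Eisenstein. It suffices to show that no ratio of two distinct roots of $P$ is a root of unity, for then every positive power of Frobenius has irreducible characteristic polynomial.

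Fix a $2$--adic valuation with $\ord2=1$. Each root $\pi$ has $\ord(\pi-1)=1/(2g)$. Writing $\bar\pi=p/\pi$, we get
\begin{equation}\label{eq:conj}
\ord(\pi-\bar\pi)=\ord(\pi^2-p)=1/g.
\end{equation}
Suppose that $\pi'=\zeta\pi$ is a root, with $\zeta\neq1$ a root of unity. Since $\ord(\zeta-1)>0$, the order of $\zeta$ is a power of $2$, and so
$$\delta=\ord(\pi'-\pi)=\ord(\zeta-1)\in\{1,\tfrac12,\tfrac14,\ldots\}.$$

We may assume that $\pi'\neq\bar\pi$. Indeed, otherwise $\pi^2=p/\zeta$. As $p$ is unramified in $\Q(\zeta)$, the numbers $\pi$ and $-\pi$ are then conjugate over $\Q(\zeta)$. So we can replace $\pi'$ by $-\pi$, which differs from $\bar\pi$ because $\pi$ has degree greater than $2$.

Now $y=\pi+\bar\pi-p-1$ and $y'=\pi'+\bar\pi'-p-1$ are distinct roots of $R_X$, and
$$y'-y=(\pi'-\pi)(\pi'-\bar\pi)/\pi'.$$
Put $d=\ord(y'-y)$. By \eqref{eq:conj}, the two factors in the numerator either have the same valuation or both have valuation at least $1/g$. Hence
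\begin{equation}\label{eq:half}
d\leq2/g\quad\Longrightarrow\quad d=2\delta.
\end{equation}

To compute $d$, let $r_m$ be the coefficients of $R_X$ and let $2^a$ be the exact power of $2$ dividing $g$. The coefficient of $W^i$ in $y^{-g}R_X(y(1+W))$ is
$$\binom gi+\sum_{i\leq m<g}\binom mi r_my^{m-g},\qquad\text{where }\ \ord(r_my^{m-g})\geq m/g.$$
It is zero for $i=0$ and a unit for $i=2^a$. If $a\geq1$, it has valuation $1/g$ for $i=1$, by the hypothesis on $r_1$, and valuation greater than $1/g$ for $1<i<2^a$. The Newton polygon therefore leaves two possibilities:
$$d=\frac1g\ \text{ and }\ g\neq2^a,\qquad\text{or}\qquad d=\frac{2^a}{g(2^a-1)}\ \text{ and }\ a\geq1.$$
In both cases $d\leq2/g$, and since $g\geq3$ the number $d$ is not an integral power of $2$. This contradicts \eqref{eq:half}.
\end{proof}

\section{Setting Up the Problem}

\subsection{Genus Theory with Three Ramified Places}\label{sec:genus}
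We keep the notation $K'=K(\sqrt u)$, and write $P'$ for the place of $K'$ above a place $P\in S(u)$.

\begin{lem}\label{lem:class}
Let $S(u)=\{P_1,P_2,P_3\}$ with $\deg P_1=1$. Suppose that the only $f\in\Sel(K')$ for which $\chi_f$ vanishes at $P_1'$, $P_2'$ and $P_3'$ is the trivial class. Then $L(1,u)\equiv2\pmod4$.
\end{lem}

\begin{proof}
By \eqref{eq:cft}, the $P_i'$ generate a subgroup of odd index $m'$ in $\Pic(C')$. Since $\Sel(K)\subset\Sel(K')$, the $P_i$ likewise generate a subgroup of odd index $m$ in $\Pic(C)$. Let $\mathcal{D}$ be the lattice of divisors of degree zero supported on the $P_i$, and let $E\subset K^\times$ be the group of functions with divisor in $\mathcal{D}$. Define $\mathcal{D}'$ and $E'$ in the same way on $C'$. As $\deg P_1=1$,
$$L_C(1)=m\,[\mathcal{D}:\dv E],\qquad L_{C'}(1)=m'\,[\mathcal{D}':\dv E'].$$
Both lattices have rank $2$, so $\varphi^*\mathcal{D}=2\mathcal{D}'$ has index $4$ in $\mathcal{D}'$.

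If $e\in E'$ then $e^\sigma/e$ is a constant of norm $1$, hence $\pm1$. The value $-1$ occurs. To see this, write $\dv u=P_1+P_2+P_3+2D$ and choose $s\in K^\times$ such that $mD+\dv s$ is supported on the $P_i$; then $s(\sqrt u)^m\in E'$. Thus $[E':E]=2$, and \eqref{eq:factor} gives $L(1,u)=2m'/m$.
\end{proof}

From now on, the notation $\Sel(K)=\langle n,c\rangle$ includes the assertion that this group has order $4$.

\begin{lem}\label{lem:three}
Let $\Sel(K)=\langle n,c\rangle$. Suppose that $S(u)$ consists of places $P_1,P_2,P_3$ of degrees $1,1,2$, and that $\chi_c(P_3)=1$. Then $\Sel(K')=\langle n,c\rangle$ and $L(1,u)\equiv2\pmod4$.
\end{lem}

\begin{proof}
The restrictions of $\chi_n$ and $\chi_c$ to $S(u)$ are linearly independent. By (N1), every $f\in\Sel(K')$ therefore has square norm, and by (N2) it is represented by some $f_0\in K^\times$ with $S(f_0)\subset S(u)$. The only subsets of $S(u)$ whose sum is killed by both characters are $\emptyset$ and $S(u)$. So $f_0$ or $uf_0$ lies in $\Sel(K)$, which proves the first assertion. The second follows from Lemma \ref{lem:class}.
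\end{proof}

\subsection{Admissible Triples}

\begin{defi}
An \emph{admissible triple} $(C,x,c)$ consists of a unipotent curve $C$ of genus at least $1$, a function $x\in K$ of degree $3$, and a class $c$ with $\Sel(K)=\langle n,c\rangle$. It is \emph{pointed} if $x$ has polar divisor $3w$, where $\chi_c(w)=0$. An element $r\in\F_p$ has
\begin{itemize}
\item \emph{type A} if the zero divisor of $x-r$ is $\fa_1+\fa_2$, where $\fa_i$ is a place of degree $i$ and $\chi_c(\fa_2)=1$;
\item \emph{type B} if the zero divisor of $x-r$ is $2\fp+\fq$, where $\chi_c(\fp)=1$ and $\chi_c(\fq)=0$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop:X}
Let $(C,x,c)$ be an admissible triple of genus $\gamma$ having an element of type A and an element of type B, with places as in the definition. Then there are a function $f\in K^\times$ with $S(f)=\{\fp,\fq,\fa_2\}$ and an Eisenstein curve $X$ of genus $\gamma+1$, with a map of degree $4$ to $\mathbb{P}^1$, such that $L_X(T)=L(T,f)$.
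\end{prop}

\begin{proof}
Both $\chi_n$ and $\chi_c$ kill $\fp+\fq+\fa_2$, so there is an $f$ with the required $S(f)$. Its norm to $\F_p(x)$ has even valuation everywhere, because $\fp$ and $\fq$ lie over the same point and $\fa_2$ has residue degree $2$. The norm is thus a constant times a square. Replacing $f$ by $nf$ multiplies it by $n^3$, so we may assume that it is a square. Lemma \ref{lem:recillas} now gives $X$. Its genus is $\gamma+1$ because $L(T,f)$ has degree $2\gamma+2$, and it is Eisenstein by \eqref{eq:mod2} and Lemma \ref{lem:three}.
\end{proof}

Two tasks remain. We must construct such triples in every genus, and when $g$ is even we must control $R_X'(0)$ modulo $4$.

\section{Admissible Triples of Every Genus}

The goal of this section is the following result.

\begin{prop}\label{prop:tower}
For every $\gamma\geq2$ there is a pointed admissible triple $(C,x,c)$ of genus $\gamma$ with $4\mid L_C(1)$, having an element of type A and two distinct elements of type B.
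\end{prop}

\subsection{Covers with Two Ramified Places}

\begin{lem}\label{lem:two}
Let $\Sel(K)=\langle n,c\rangle$. Suppose that $\dv u=P_1+P_2+2D$, where $P_1$ and $P_2$ are distinct places of degree $1$, and that
$$\chi_c(P_1)=\chi_c(P_2)=0,\qquad\chi_c(D)=1.$$
Then $\Sel(K')=\langle n,c\rangle$.
\end{lem}

\begin{proof}
Let $f\in\Sel(K')$. If $Nf$ is a square, the set $S(f_0)$ in (N2) has even degree, so it is $\emptyset$ or $S(u)$, and $f\in\langle n,c\rangle$. By (N1), the only other possibility is that $Nf$ represents $c$. We show that this cannot happen.

Choose the representative $f$ to be a unit at $P_1'$ and $P_2'$, and take $c=Nf$. The character $\chi_f$ kills the principal divisor $\dv\sqrt u=P_1'+P_2'+\varphi^*D$. By \eqref{eq:proj},
\begin{equation}\label{eq:one}
\chi_f(P_1')+\chi_f(P_2')=\chi_c(D)=1.
\end{equation}

Now let $M=K(\sqrt c)$ and $t=f+f^\sigma+2\sqrt c\in M$. Then
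$$N_{M/K}\,t=(f-f^\sigma)^2\in uK^{\times2},\qquad ft=(f+\sqrt c)^2.$$
The second identity shows that $t$ has even valuation at the places of $M$ not above $P_1$ or $P_2$, since $K'M/M$ is unramified there. Each $P_i$ splits in $M$. At one of the two places above it, $\sqrt c$ takes the value $f(P_i')$ and $t$ is a unit. At the other, $\sqrt c$ takes the value $-f(P_i')$, and $t$ has odd valuation by the first identity.

The product formula for the Hilbert symbols $(t,\sqrt c)$ over $M$, written additively, therefore reads
$$\chi_t(\dv\sqrt c)+\chi_{-f}(P_1')+\chi_{-f}(P_2')=0.$$
By \eqref{eq:proj} the first term equals $\chi_u(\tfrac12\dv c)$. This is zero, because $\tfrac12\dv c=\varphi_*(\tfrac12\dv f)$ is the norm of a divisor of $C'$. The two minus signs cancel, so $\chi_f(P_1')+\chi_f(P_2')=0$, contrary to \eqref{eq:one}.
\end{proof}

\subsection{Doubling the Genus}

\begin{lem}\label{lem:step}
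Let $(C,x,c)$ be a pointed admissible triple of genus $\gamma$. Let $r_0$ have type A or B, let $\kappa\in\F_p^\times$, and put $u=(x-r_0)/\kappa$ and $x'=\sqrt u$. Then $(C',x',c)$ is a pointed admissible triple, and $4\mid L_{C'}(1)$. Its genus is $2\gamma+1$ if $r_0$ has type A, and $2\gamma$ if $r_0$ has type B. Moreover:
\begin{enumerate}
\item if $r$ has type A or B and $(r-r_0)/\kappa=\rho^2$ with $\rho\in\F_p^\times$, then $\pm\rho$ have the same type for the new triple;
\item if $r_0$ has type A, then $0$ has type A for the new triple.
\end{enumerate}
\end{lem}

\begin{proof}
For type A we have $S(u)=\{w,\fa_1,\fa_2\}$, and Lemma \ref{lem:three} applies. For type B we have $\dv u=\fq+w+2(\fp-2w)$, and Lemma \ref{lem:two} applies. In both cases $\Sel(K')=\langle n,c\rangle$. The genus and the unipotence of $C'$ follow from \eqref{eq:factor} and \eqref{eq:mod2}, which also show that $L_{C'}(1)$ is a product of two even numbers. The function $x'$ has polar divisor $3w'$. Finally, the degree of a place and the value of $\chi_c$ at it are inherited by the places above it whenever it splits or ramifies. This gives the remaining assertions.
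\end{proof}

To iterate the lemma we must keep elements of both types. Consider the following two conditions on a pointed admissible triple.
\begin{itemize}
\item[(E)] There are $a$ of type A and distinct $b,b'$ of type B with
$$\lambda\big(-(a-b)(a-b')\big)=-1.$$
\item[(O)] For $p\equiv1\pmod4$: there are $b$ of type B and $a,a'$ of type A with
$$\lambda\big((b-a)(b-a')\big)=-1.$$
For $p\equiv3\pmod4$: condition (E) holds.
\end{itemize}

\begin{lem}\label{lem:digits}
From a pointed admissible triple of genus $\gamma$ satisfying \textup{(E)}, respectively \textup{(O)}, Lemma \ref{lem:step} produces one of genus $2\gamma$, respectively $2\gamma+1$, satisfying both \textup{(E)} and \textup{(O)}.
\end{lem}

\begin{proof}
Suppose first that we can choose $r_0$, together with $a$ of type A and $b$ of type B, so that
\begin{equation}\label{eq:triple}
\lambda(a-r_0)=\lambda(b-r_0)=-\lambda(b-a).
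\end{equation}
Take $\kappa=a-r_0$. In the new triple $\pm1$ have type A and $\pm\beta$ have type B, where $\beta^2=(b-r_0)/\kappa$. Since $\beta^2-1=(b-a)/\kappa$ is a non--residue, both conditions hold.

Assume (E). Then $\lambda(a-b')=-\lambda(b-a)$, and this remains true when $b$ and $b'$ are interchanged. The product of the two signs
$$\lambda\big((a-b')(b-b')\big)\qquad\text{and}\qquad\lambda\big((a-b)(b'-b)\big)$$
is $-1$, so after interchanging if necessary the first is $+1$. Then \eqref{eq:triple} holds with $r_0=b'$.

Assume (O) with $p\equiv1\pmod4$. The same argument, with the roles of the two types exchanged, gives \eqref{eq:triple} with $r_0=a'$.

Finally assume (O) with $p\equiv3\pmod4$, so that $\lambda(b-a)=\lambda(b'-a)$. Take $r_0=a$ and $\kappa=b-a$. In the new triple $0$ has type A, while $1$ and $\pm\beta$ have type B, where $\beta^2=(b'-a)/\kappa\neq1$. Choose the sign so that $\lambda(\beta)=1$. Then (E) holds for the elements $0$, $1$ and $\beta$.
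\end{proof}

\subsection{Starting in Genus One}

\begin{lem}\label{lem:st}
If $p\geq7$, there are $s,t\in\F_p$ such that
$$s,\qquad t,\qquad1-4s,\qquad1-t,\qquad(t-s)^2-t+2s$$
are non--residues and $1-4s+3t$ is a non--zero square.
\end{lem}

\begin{proof}
For $p=11$ take $(s,t)=(7,10)$. For the other primes we take $t=4s$, and the requirements become
\begin{equation}\label{eq:four}
\lambda(s)=\lambda(1-4s)=-1,\qquad\lambda(9s-2)=\lambda(8s+1)=1.
\end{equation}
Consider
$$\Sigma=\sum_{s\in\F_p}\big(1-\lambda(s)\big)\big(1-\lambda(1-4s)\big)\big(1+\lambda(9s-2)\big)\big(1+\lambda(8s+1)\big).$$
The four linear forms have distinct roots, and the summand vanishes at each root. Indeed, at $s=0$, $1/4$ and $2/9$ one of $s$ and $1-4s$ is a non--zero square, and at $s=-1/8$ we have $9s-2=25s$. So $\Sigma/16$ counts the solutions of \eqref{eq:four}.

Expand the product. The sums with one linear form vanish, and the six sums with two forms are $\pm1$. By Hasse's theorem, the four sums with three forms are at most $2\sqrt p$ in absolute value, and the last sum is at most $2\sqrt p+1$. Hence $\Sigma\geq p-10\sqrt p-7$, which is positive for $p\geq127$. For the smaller primes, solutions of \eqref{eq:four} are as follows.
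$$\begin{array}{c|l||c|l}
s&p&s&p\\ \hline
2&13,\ 59,\ 83&11&73\\
3&7,\ 17,\ 19,\ 29,\ 41,\ 43,\ 79,\ 101&15&23,\ 31,\ 89\\
6&61,\ 103,\ 107,\ 113&19&47,\ 53\\
8&37&21&71\\
10&97,\ 109&27&67
\end{array}$$
This covers every prime $p\geq7$.
\end{proof}

\begin{lem}\label{lem:base}
For every $p\geq5$ there is a pointed admissible triple of genus $1$ satisfying \textup{(E)}, and there is one satisfying \textup{(O)}.
\end{lem}

\begin{proof}
Let $C$ be an elliptic curve $y^2=zQ(z)$, with $Q$ monic, quadratic and irreducible, and put $x=y+mz$ with $m\in\F_p$. There is exactly one rational point of order $2$, so $C$ is unipotent and $\Sel(K)=\langle n,z\rangle$. At the point at infinity $w$ the function $z/(y/z)^2$ takes the value $1$, so $\chi_z(w)=0$. Thus $(C,x,z)$ is a pointed admissible triple.

The zero divisor of $x-r$ is given by the factorization of the cubic
$$G_r(z)=zQ(z)-(r-mz)^2.$$
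So $r$ has type A if $G_r$ has a monic irreducible quadratic factor whose constant term is a non--residue. It has type B if $G_r$ has a double root which is a non--residue and a simple root which is a non--zero square.

Let $p\geq7$, and take $s,t$ from Lemma \ref{lem:st}. Put $m=0$ and $Q(z)=(z-s)^2-z+2s$. This quadratic has discriminant $1-4s$, and
$$zQ(z)-s^2=(z-s)^2(z-1).$$
Hence $\pm s$ have type B. Next, $tQ(t)=a^2$ for some $a\in\F_p^\times$. The quadratic $G_{\pm a}(z)/(z-t)$ has constant term $Q(t)$ and discriminant $(1-t)(1-4s+3t)$, so $\pm a$ have type A. Finally $s^2-a^2=(t-s)^2(1-t)$ is a non--residue; it is non--zero because $a$ and $\pm s$ have different types. This gives both (E) and (O).

Let $p=5$. For $Q=z^2+3$ and $m=0$ we have
$$G_0=z(z^2+3),\qquad G_1=(z-3)^2(z-4),\qquad G_2=(z-2)^2(z-1),$$
and (E) holds with $(a,b,b')=(0,1,2)$. For $Q=z^2+z+1$ and $m=3$ we have
$$G_4=(z-2)^2(z-4),\quad G_3=(z-2)(z^2+4z+2),\quad G_2=(z-3)(z^2+3),$$
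and (O) holds with $(b,a,a')=(4,3,2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Start from Lemma \ref{lem:base}, and pass from genus $\lfloor\gamma/2\rfloor$ to genus $\gamma$ by Lemma \ref{lem:digits}. By induction, for every $\gamma\geq2$ we obtain a triple satisfying (E) and (O). Condition (E) supplies the required elements, and $4\mid L_C(1)$ by Lemma \ref{lem:step}.
\end{proof}

\section{The Linear Coefficient in Even Genus}

In this section we prove the following.

\begin{prop}\label{prop:even}
For every even $g\geq4$ there is an Eisenstein curve $X$ of genus $g$, with a map of degree at most $4$ to $\mathbb{P}^1$, such that $R_X'(0)\equiv2\pmod4$.
\end{prop}

Since $R_X'(0)$ is even for every Eisenstein curve of genus at least $2$, it is enough to exhibit two such curves for which it takes different values modulo $4$.

\subsection{$L$--Functions Modulo $4$}
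For $S\supset S(f)$ define the character sum
$$\eta_S(f)=\sum_{v\notin S}\chi_f(v)\tau_v\in\F_2[[T]],\qquad\tau_v=\frac{T^{\deg v}}{1+T^{\deg v}},$$
and write $\eta(f)$ when $S=S(f)$. Comparing Euler factors gives
\begin{equation}\label{eq:mod4}
L_S(T,f)\equiv Z_S(T)\big(1+2\eta_S(f)\big)\pmod4.
\end{equation}

We write $\OO(k)$ for an element of $\F_2(T)$ with a pole of order at most $k$ at $T=1$. Adding places of degree at most $2$ to $S$ changes $\eta_S(f)$ by $\OO(2)$. In particular, if $S(f_1)$ and $S(f_2)$ consist of such places, then
\begin{equation}\label{eq:add}
\eta(f_1f_2)=\eta(f_1)+\eta(f_2)+\OO(2).
\end{equation}

\begin{lem}\label{lem:poles}
Let $C$ be unipotent of genus $\gamma\geq1$.
\begin{enumerate}
\item If $f\notin\F_p^\times K^{\times2}$, and $S\supset S(f)$ is a non--empty finite set of places of degree at most $2$, then $\eta_S(f)=\OO(2\gamma-1+\deg S)$.
\item If $S(f)$ consists of places of degrees $1,1,2$ and $L(1,f)\equiv2\pmod4$, then $\eta(f)$ has a pole of order exactly $2\gamma+2$ at $T=1$.
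\item If $(C,x,c)$ is a pointed admissible triple with $4\mid L_C(1)$, then $\eta(f)=\OO(2\gamma-1)$ for all $f\in\Sel(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the situation of (1), define $H\in\mathbb{Z}[T]$ by
$$2H(T)=(1-pT)L_S(T,f)-Z_S^*(T).$$
By \eqref{eq:mod2} and \eqref{eq:mod4}, $\eta_S(f)$ is the reduction of $H(T)/(1+T)^{2\gamma-1+\deg S}$. This proves (1).

In (2), take $S=S(f)$. Then $Z_S^*$ has a double zero at $T=1$, and $L'(1,f)$ is even by \eqref{eq:mod2}. Modulo $4$ we find
$$2H(1)=(1-p)L(1,f)\equiv0,\qquad2H'(1)=-pL(1,f)+(1-p)L'(1,f)\equiv2.$$
So the reduction of $H$ has a simple zero at $T=1$, as required.

For (3) it suffices to treat $n$ and $c$. The series $\eta(n)$ is the reduction of $TZ_C'/Z_C$, which is zero because $Z_C$ is a square modulo $2$. Also $\eta(c)=\eta_S(c)$ with $S=\{w\}$. Here $L_S(T,c)=(1-T)L(T,c)$ and $Z_S^*=L_C$, so $H(1)=-L_C(1)/2$ is even.
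\end{proof}

\subsection{A Product Formula}

\begin{lem}\label{lem:product}
Let $C$ be unipotent of genus $\gamma\geq1$, let $K'=K(\sqrt u)$ and $f\in K'^\times$, and put $F=Nf$. Suppose that $S(u)$ and $S(F)$ are distinct non--empty sets, each of degree at most $4$. Suppose also that $S=S(u)\cup\varphi(S(f))$ consists of places of degree at most $2$, and that $\deg S\leq6$. Then
$$\eta(f)=\eta(u)\eta(F)+\OO(2\gamma+5),$$
where $\eta(f)$ is formed on $C'$, and $\eta(u)$ and $\eta(F)$ on $C$.
\end{lem}

\begin{proof}
Let $S'=\varphi^{-1}(S)$, and group the places outside $S'$ according to the place $v$ below them. By \eqref{eq:proj}, a split $v$ contributes $\chi_F(v)\tau_v$ to $\eta_{S'}(f)$, and an inert $v$ contributes $\chi_F(v)\tau_v^2$. Hence
\begin{equation}\label{eq:push}
\eta_{S'}(f)=\eta_S(F)+\sum_{v\notin S}\chi_u(v)\chi_F(v)(\tau_v+\tau_v^2).
\end{equation}

To evaluate the last sum, put
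$$\Theta(T)=\tfrac14\big(Z_S(T)-L_S(T,u)-L_S(T,F)+L_S(T,uF)\big).$$
This is the generating series of the effective divisors $D$ prime to $S$ with $\chi_u(D)=\chi_F(D)=1$. The three $L$--functions are polynomials, so $(1-pT)\Theta\in\mathbb{Z}[T]$. By \eqref{eq:mod2}, the reduction of $\Theta/Z_S$ is $\OO(2\gamma+5)$.

Now work over $\F_2[\epsilon_1,\epsilon_2]/(\epsilon_1^2,\epsilon_2^2)$, and put
$$[D]=(1+\epsilon_1)^{\chi_u(D)}(1+\epsilon_2)^{\chi_F(D)}.$$
This is multiplicative in $D$, and $([v]-1)^2=0$. Summing over effective divisors prime to $S$, we obtain
$$\frac1{Z_S}\sum_D[D]\,T^{\deg D}=\prod_{v\notin S}\big(1+([v]-1)\tau_v\big).$$
The coefficient of $\epsilon_1\epsilon_2$ in this identity gives
$$\frac{\Theta}{Z_S}\equiv\eta_S(u)\eta_S(F)+\sum_{v\notin S}\chi_u(v)\chi_F(v)(\tau_v+\tau_v^2)\pmod2.$$
Together with \eqref{eq:push} and Lemma \ref{lem:poles}(1), this shows that
$$\eta_{S'}(f)=\eta_S(u)\eta_S(F)+\OO(2\gamma+5).$$

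It remains to drop the subscripts. The places in $S'$ have degree $1$, $2$ or $4$, so the left side changes by $\OO(4)$. Each factor on the right changes by $\OO(2)$, while $\eta(u)$ and $\eta(F)$ are $\OO(2\gamma+3)$ by Lemma \ref{lem:poles}(1). All these changes are absorbed by the error term.
\end{proof}

\subsection{Genus Four}
In the smallest case the error term of Lemma \ref{lem:product} is too large, and we use hyperelliptic curves instead.

\begin{lem}\label{lem:g4}
Proposition \ref{prop:even} holds for $g=4$.
\end{lem}

\begin{proof}
Let $Q\in\F_p[x]$ be monic and irreducible of degree $8$, with $\lambda(Q(0))=-1$, and let $X$ be the curve $y^2=xQ(x)$. Take $K=\F_p(x)$ and $u=xQ$, so that $S=S(u)=\{0,\infty,Q\}$. Properties (N1) and (N2) give $\Sel(K')=\langle n,x\rangle$. The character $\chi_x$ takes the value $1$ at the place above $Q$, so Lemma \ref{lem:class} applies. With \eqref{eq:mod2}, it shows that $X$ is Eisenstein.

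Let $l_i$ and $r_i$ be the coefficients of $L_X$ and $R_X$. Since $r_0,\ldots,r_3$ are even, \eqref{eq:R} gives
$$L_X(T)\equiv\sum_{i=0}^4r_iT^{4-i}(1+T^2)^i\pmod4,$$
and so $r_1\equiv l_1+l_3\pmod4$. The series $Z_S$ does not depend on $Q$, and $Z_S\equiv1+T^8\pmod2$. Hence \eqref{eq:mod4} yields
$$R_X'(0)\equiv e+2\sum_{\deg v=3}\chi_u(v)\pmod4,$$
where $e$ is independent of $Q$. Let $M$ be the product of the monic irreducible cubics. It now suffices to show that the Jacobi symbol $(Q/M)$ takes both values as $Q$ varies.

Let $\Lambda$ be the von Mangoldt function of $\F_p[x]$. By the Riemann Hypothesis for curves, a non--trivial Dirichlet character $\psi$ whose modulus has degree $m$ satisfies $|\sum\Lambda(h)\psi(h)|\leq(m-1)p^4$, the sum being over monic $h$ of degree $8$. Since $\deg M<p^3$, for either sign we have
$$\sum_{h}\Lambda(h)\big(1-\lambda(h(0))\big)\left(1\pm\left(\frac hM\right)\right)\geq p^8-2p^7>2.$$
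The proper prime powers of degree $8$ are squares. Among them only $x^8$ can contribute, and it contributes at most $2$. So there is a suitable $Q$ for each sign.
\end{proof}

\subsection{Comparing Two Towers}

\begin{proof}[Proof of Proposition \ref{prop:even}]
By Lemma \ref{lem:g4} we may write $g=2\gamma+2$ with $\gamma\geq2$. Note that
\begin{equation}\label{eq:gap}
2\gamma+5<4\gamma+2.
\end{equation}
Take $(C,x,c)$ of genus $\gamma$ from Proposition \ref{prop:tower}. Let $a$ have type A, with places $\fa_1,\fa_2$, and let $b_1\neq b_2$ have type B, with places $\fp_i,\fq_i$. Put
$$u_0=\frac{x-b_1}{a-b_1},\qquad u_1=\frac{x-a}{b_2-a},\qquad u_2=u_1\,\frac{b_2-b_1}{x-b_1},$$
and let $C_j$ be the curve with function field $K(x_j)$, where $x_j=\sqrt{u_j}$. The ramified places are
$$S(u_0)=\{w,\fq_1\},\qquad S(u_1)=\{w,\fa_1,\fa_2\},\qquad S(u_2)=\{\fq_1,\fa_1,\fa_2\}.$$
All zeros and poles of rational functions of $T$ below are taken at $T=1$.

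\emph{Step 1: $\eta(u_0)$ has a pole of order exactly $2\gamma$.}
By Lemma \ref{lem:step}, $(C_0,x_0,c)$ is a pointed admissible triple of genus $2\gamma$, for which $1$ has type A. Let $f_0=x_0-1$. Its norm $F_0$ is a constant multiple of $x-a$. By Lemmas \ref{lem:three} and \ref{lem:poles}(2), $\eta(f_0)$ and $\eta(F_0)$ have poles of orders exactly $4\gamma+2$ and $2\gamma+2$. Lemma \ref{lem:product} applies with $S=\{w,\fq_1,\fa_1,\fa_2\}$, and the claim follows from \eqref{eq:gap}.

\emph{Step 2: the two curves.}
Let $j\in\{1,2\}$. By Lemma \ref{lem:three} and \eqref{eq:mod2}, $(C_j,x_j,c)$ is an admissible triple of genus $2\gamma+1$. The places $\fa_1,\fa_2$ ramify in $C_j$, and $\fp_2,\fq_2$ split because $u_j(b_2)=1$. So $0$ has type A and $1$ has type B. Proposition \ref{prop:X} gives a function $f_j$ on $C_j$ and an Eisenstein curve $X_j$ of genus $g$ with $L_{X_j}(T)=L(T,f_j)$.

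The norm $F_j\in K^\times$ of $f_j$ has $S(F_j)=\{\fp_2,\fq_2,\fa_2\}$. Lemma \ref{lem:product} applies with $\deg S=6$, and gives
\begin{equation}\label{eq:fj}
\eta(f_j)=\eta(u_j)\eta(F_j)+\OO(2\gamma+5).
\end{equation}
By Lemmas \ref{lem:three} and \ref{lem:poles}(2), both $\eta(u_j)$ and $\eta(F_j)$ have poles of order exactly $2\gamma+2$.

\emph{Step 3: $\eta(f_1)+\eta(f_2)$ has a pole of order exactly $2g-2$.}
The products $F_1F_2$ and $u_0u_1u_2$ lie in $\Sel(K)$. By \eqref{eq:add} and Lemma \ref{lem:poles}(3),
$$\eta(F_1)+\eta(F_2)=\OO(2\gamma-1),\qquad\eta(u_1)+\eta(u_2)=\eta(u_0)+\OO(2\gamma-1).$$
Adding the two cases of \eqref{eq:fj} and using \eqref{eq:gap}, we obtain
$$\eta(f_1)+\eta(f_2)=\eta(u_0)\eta(F_1)+\OO(4\gamma+1).$$
By Step 1 the product on the right has a pole of order $4\gamma+2=2g-2$.

\emph{Step 4: conclusion.}
By \eqref{eq:factor}, \eqref{eq:Zstar} and \eqref{eq:mod4}, we have modulo $4$
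$$(1-pT)L_{X_j}(T)\equiv(1-T)(1-T^2)L_C(T)L(T,u_j)+2(1+T)^{2g+1}\eta(f_j).$$
Subtract the case $j=2$ from the case $j=1$, divide by $2$, and reduce modulo $2$. Since $L(T,u_1)\equiv L(T,u_2)\pmod2$, the first terms on the right give a polynomial divisible by $(1+T)^{2\gamma+3}$. By Step 3, the second terms give a zero of order exactly $3$. Hence the reduction of $\tfrac12(L_{X_1}-L_{X_2})$ has a zero of order exactly $2$.

Modulo $2$, the argument of $R_X$ in \eqref{eq:R} is $(1+T)^2/T$. So the reduction of $\tfrac12(R_{X_1}-R_{X_2})$ has a simple zero at $y=0$. This means that
$$R_{X_1}'(0)\not\equiv R_{X_2}'(0)\pmod4,$$
and one of $X_1$ and $X_2$ has the required property.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $g\geq3$ is odd, apply Proposition \ref{prop:X} to the triple of genus $g-1$ given by Proposition \ref{prop:tower}. If $g\geq4$ is even, apply Proposition \ref{prop:even}. In each case we obtain an Eisenstein curve of genus $g$, with a map of degree at most $4$ to $\mathbb{P}^1$, which satisfies the hypotheses of Lemma \ref{lem:simple}. Its Jacobian is therefore absolutely simple.
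\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Absolute simplicity is unaffected by extending the ground field, so we may assume that $k$ is a prime field. For $g=1$ any elliptic curve will do. For $k=\F_p$, the case $g=2$ is in \cite{HZ} and the cases $g\geq3$ are Theorem \ref{thm:main}. For $k=\Q$ and $g\geq2$, Zarhin \cite{Z} proved that the Jacobian of $y^2=h(x)$ has geometric endomorphism ring $\mathbb{Z}$ whenever $h$ has degree $2g+1$ and Galois group $S_{2g+1}$.
\end{proof}

\end{document}
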